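\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Eb}{\overline{\mathbf E}}
\newcommand{\Ph}{\widehat{\mathbf P}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{Existence of Stationary Measures for Random Walks\\ in a Nonreversible Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lyons and Schramm showed how to obtain an equivalent stationary measure for the environment and scenery seen by a random walker, provided that an invariant family of stationary measures for the underlying Markov chains is given. We construct such a family for uniformly elliptic i.i.d.\ environments on $\Z^d$, $d\ge3$, whenever the disorder is weak or the local drift is small, and for any fixed ellipticity ratio when $d$ is large. No reversibility, symmetry or ballisticity is assumed. We find the optimal tail exponent of the density and show that the walk is transient. On every transient quasi-transitive graph of polynomial growth, we show that the existence of a density with enough moments is stable under all small local perturbations.
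\end{abstract}

\section{Introduction}

A walker in a random environment lingers in some places and avoids others, so the environment that it sees around itself is not distributed as the original one. One would like to compensate for this by reweighting the law of the environment until the walker's view becomes stationary. If the new law is equivalent to the old one, then the ergodic theorem applies to what the walker observes, including any random scenery.

Lyons and Schramm (1999) gave a general rule for doing this. Their theorem takes as input a stationary measure $\nu_\xi$ for the Markov chain in each environment $\xi$, chosen invariantly and with finite mean. For reversible or doubly stochastic chains, one can often write $\nu$ down. When the transition probabilities at different sites are chosen independently, there is usually no formula, and the existence of $\nu$ is a basic open problem; see Drewitz and Ram\'\i rez (2014).

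On $\Z^d$ with $d\ge2$, existence has been proved in the following situations. Lawler (1982) treated \textbf{balanced} environments, those with no drift at any site. Sabot (2013) treated Dirichlet environments for $d\ge3$. Under conditions that force the walk to be ballistic, existence is due to Bolthausen and Sznitman (2002), Berger, Cohen and Rosenthal (2016), and Peretz (2022). (A recent preprint, OpenAI (2026), derives ballisticity from transience in a direction.) Closest to the present work is Fehrman (2017), who treated small \emph{isotropic} perturbations of Brownian motion for $d\ge3$. He relied on the renormalization of Sznitman and Zeitouni (2006), the continuous counterpart of Bricmont and Kupiainen (1991). For small perturbations of simple random walk, Baur and Bolthausen (2015) proved transience under a weaker symmetry assumption.

We shall not need any symmetry, nor shall we need to know whether the walk is ballistic. The dimension does matter, however, as two examples show.

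\begin{example}\label{x.line}
Give each directed edge of $\Z$ weight $1$ or $1+\eps$ by independent fair coin tosses. Let the walker leave each site along an edge chosen proportionally to its weight. The walk is recurrent (Solomon (1975)), so its stationary measures are the multiples of the reversible one. For these, $\log(\nu_\xi(n)/\nu_\xi(0))$ stays within a bounded distance of a nondegenerate random walk indexed by $n$. These variables are not tight, so there is no invariant choice of a positive $\nu$, however small $\eps>0$ is.
\end{example}

\begin{example}\label{x.space}
Use the same rule on $\Z^3$, but with six coins of arbitrary biases, one for each direction. In general the law has no symmetry other than translations. Theorem \ref{t.main} shows that there is an $\eps_0>0$ such that for $\eps<\eps_0$ and every choice of the coins, an equivalent stationary probability measure exists.
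\end{example}

We use the notation of Lyons and Schramm. Let a group $\Gamma$ act on a countable set $V$ and, preserving the measure, on a probability space $(\Xi,\mathcal F,\P)$. A \textbf{random environment} is a measurable family of transition matrices $p_\xi$ on $V$, and a \textbf{scenery} is a measurable function on $\Xi\times V$. Invariance always refers to the diagonal action. Given $\nu:\Xi\times V\to[0,\infty)$, let $\Ph_x$ be the joint law of $\xi$ and the $p_\xi$-chain started at $x$, multiplied by $\nu_\xi(x)$. Let $\mathcal I$ be the $\sigma$-field of invariant events in $\Xi\times V^{\mathbb N}$, and let $\mathcal S$ be the time shift of the trajectory.

For $V=\Gamma=\Z^d$, call an invariant environment \textbf{i.i.d.\ and $\kappa$-elliptic} if it allows only nearest-neighbor steps and the vectors $(p(x,x+e))_{|e|=1}$, $x\in\Z^d$, are i.i.d.\ with all entries at least $\kappa>0$.

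\begin{theorem}\label{t.main}
There are absolute constants $d_0$ and $\delta>0$, and constants $\eps(d,\kappa)>0$, with the following property. Let $p$ be an i.i.d.\ $\kappa$-elliptic environment on $\Z^d$, $d\ge3$, that satisfies at least one of these conditions:
\begin{enumerate}
\item[(a)] $\sum_e\E\,|p(0,e)-\E p(0,e)|<\eps(d,\kappa)$;
\item[(b)] $\E\,\bigl|\sum_e p(0,e)\,e\bigr|<\eps(d,\kappa)$;
\item[(c)] $d\ge d_0$, and $d^{-\delta}\le 2d\,p(0,e)\le d^{\delta}$ for all unit vectors $e$.
\end{enumerate}
Then there is an invariant $\nu$ such that $\nu_\xi$ is stationary for $p_\xi$, $\E\nu(0)=1$, and
\begin{equation}\label{e.tail}
\E\exp\bigl(|\log\nu(0)|^\alpha\bigr)<\infty\qquad\text{for all }0<\alpha<d.
\end{equation}
Consequently, $\Ph_0$ is a probability measure, is equivalent to the unweighted law, and is $\mathcal S$-invariant on $\mathcal I$. Moreover, the walk is a.s.\ transient.
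\end{theorem}

The function $\nu$ depends on $\xi$ only through the environment, so the scenery may be coupled to the environment in any invariant way. By the ergodicity theorem of Kozlov (1985), the walk has the deterministic velocity $\E[\nu(0)\sum_e p(0,e)e]$.

Condition (a) permits rare strong defects. Condition (b) permits strong disorder at every site, so long as it produces little drift. In (c), neither the disorder nor the bias along the coordinate axes need be small. The range of $\alpha$ in \eqref{e.tail} is optimal up to its endpoint (Example \ref{x.trap}).

One expects the conclusion to hold for every uniformly elliptic i.i.d.\ environment with $d\ge3$. That would answer the question of Kalikow (1981) whether all such walks are transient. We do not prove it. Theorem \ref{t.open} shows that, for each $\kappa$, the laws satisfying the conclusion form a weakly open set; what is missing is that this set is closed. We also leave open the case $d=2$ and that of graphs of superpolynomial growth.

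The proof uses no renormalization. We approximate $\nu$ by killing the walk at a small rate. If the approximation varies in space by at most a small power of the distance, then its logarithm satisfies an $\ell^2$ Lipschitz bound at that environment. We show that such a bound on half of the probability space already gives Gaussian tails. A continuity argument in the killing rate then closes the loop.

\section{Definitions}

Let $G=(V,E)$ be a connected locally finite graph with maximal degree $\Delta$, and let $\Gamma$ be a closed quasi-transitive group of automorphisms of $G$. Fix $o\in V$ and write $\br z:=1+\operatorname{dist}(o,z)$. We say that $G$ has \textbf{dimension} $d$ if the volume of a ball of radius $r\ge1$ lies between two positive multiples of $r^d$. \emph{From now on, $G$ has dimension $d\ge3$.}

We use some standard facts, for which see Woess (2000), Sections 5 and 12. These graphs are exactly the quasi-transitive graphs of polynomial growth on which simple random walk is transient. The group $\Gamma$ is unimodular. There is $\iota>0$ such that the edge boundary of each finite $A\subset V$ satisfies
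\begin{equation}\label{e.iso}
|\partial A|\ge\iota\,|A|^{1-1/d}.
\end{equation}
On $\Z^d$, the Loomis--Whitney inequality allows $\iota=1$.

Let $o_1,\dots,o_l$ represent the orbits, and let $m_i$ be the Haar measure of the stabilizer of $o_i$, normalized so that $\sum_i m_i^{-1}=1$. For an invariant function $f$ on $\Xi\times V$, write $\Eb f=\Eb f(x):=\sum_i m_i^{-1}\E f(o_i)$. The Mass-Transport Principle (Benjamini, Lyons, Peres and Schramm (1999), Section 3) says that for invariant $f\ge0$ on $\Xi\times V\times V$,
\begin{equation}\label{e.mtp}
\Eb\sum_y f(x,y)=\Eb\sum_y f(y,x).
\end{equation}

A \textbf{density} for an invariant environment $p$ is an invariant measurable $\nu\ge0$ with $\Eb\nu=1$ and $\nu_\xi p_\xi=\nu_\xi$ for every $\xi$. Theorem 3.1 of Lyons and Schramm (1999) states that if $\nu$ is a density, then $\sum_i m_i^{-1}\Ph_{o_i}$ is a probability measure that is $\mathcal S$-invariant on $\mathcal I$.

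We now take $\Xi:=[0,1]^V$ with product Lebesgue measure and call $\xi(x)$ the \textbf{label} of $x$. Let $\cE=\cE(\kappa,R)$ be the set of invariant environments such that, for each $x$, the measure $p_\xi(x,\cdot)$ is supported on $x$ and its neighbors, gives each neighbor mass at least $\kappa>0$, and depends only on the labels within distance $R$ of $x$. We measure distance in $\cE$ by
\[
\|p-p'\|_1:=\Eb\sum_{y\sim x}|p(x,y)-p'(x,y)|.
\]
By ellipticity and the ergodicity of $\P$, a density for $p\in\cE$ is a.s.\ positive everywhere.

Call $p\in\cE$ \textbf{regular} if the following hold:
\begin{itemize}
\item $p$ has a density $\nu$ that is an equivariant function of $p_\xi$, and every density equals it a.s.;
\item $\Eb\exp(|\log\nu|^\alpha)<\infty$ for all $0<\alpha<d$;
\item the random variable $\sum_{k\ge0}p_\xi^k(o,o)$ has finite moments of all orders.
\end{itemize}

We shall need one concentration inequality.

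\begin{lemma}\label{l.blm}
Let $Z$ be a bounded measurable function on $\Xi$. Suppose that
\[
\sum_{z\in V}\bigl(Z(\xi)-Z(\xi^z)\bigr)_+^2\le\sigma^2
\]
whenever each $\xi^z$ agrees with $\xi$ off $z$. Then $\operatorname{Var}Z\le\sigma^2$, and $\log\E e^{s(Z-\E Z)}\le s^2\sigma^2/2$ for $s\ge0$.
\end{lemma}

\noindent For finitely many labels, see Theorem 3.1 and the proof of Theorem 6.7 in Boucheron, Lugosi and Massart (2013). In general, the conditional expectations of $Z$ given finitely many labels inherit the hypothesis by Jensen's inequality, and they converge to $Z$.

\section{Proofs}

Parts (a) and (b) of Theorem \ref{t.main} are consequences of a stability theorem.

\begin{theorem}\label{t.open}
Let $G$ be a quasi-transitive graph of dimension $d\ge3$. Suppose that $p\in\cE$ has a density $\nu$ with $\Eb[\nu^{25d}+\nu^{-25d}]<\infty$. Then there is $\eps>0$ such that every $p'\in\cE$ with $\|p-p'\|_1<\eps$ is regular. In particular, the regular environments form an open subset of $\cE$.
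\end{theorem}

\begin{corollary}\label{c.weak}
There is $\eps=\eps(G,\Gamma,\kappa,R)>0$ such that every $p\in\cE$ with $\|p-\E p\|_1<\eps$ is regular.
\end{corollary}

We first set up the approximate densities. Let $\kappa'\in[\kappa,1]$ be an upper bound for the probabilities of steps to neighbors; we take $\kappa'=1$ except in the proof of (c). With $\vec E$ the set of directed edges, put
\[
\cA:=[\kappa,\kappa']^{\vec E}\ \subset\ \cB:=[\kappa/2,2\kappa']^{\vec E},
\]
with the product topology. We regard $p_\xi$ as an element of $\cA$, and elements of $\cB$ as jump rates. For $a\in\cB$, write $a(x):=\sum_{y\sim x}a(x,y)$ and $\mathcal L_af(x):=\sum_{y\sim x}a(x,y)(f(y)-f(x))$. For $0<\lambda\le4\Delta$, define
\[
g_a:=(\lambda-\mathcal L_a)^{-1}=\sum_{k\ge0}\frac{(2\Delta)^k}{(\lambda+2\Delta)^{k+1}}\Bigl(I+\frac{\mathcal L_a}{2\Delta}\Bigr)^k,
\qquad
\pi_a(y):=\lambda\sum_x g_a(x,y).
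\]
We suppress $\lambda$ from the notation.

The matrix $I+\mathcal L_a/(2\Delta)$ is stochastic, so $g_a(x,y)$ decays exponentially in the distance. Since $G$ has polynomial growth, $\pi_a(y)$ is continuous in $(a,\lambda)$, and it is bounded uniformly in $a$ and $y$ when $\lambda$ is bounded away from $0$. It satisfies
\begin{equation}\label{e.bal}
(\lambda+a(x))\,\pi_a(x)=\lambda+\sum_{y\sim x}\pi_a(y)\,a(y,x).
\end{equation}
From this we read off that $\pi_a\ge\lambda/(\lambda+2\Delta)$, that $1/2\le\pi_a\le2$ when $\lambda=4\Delta$, and that
\begin{equation}\label{e.har}
\pi_a(y)\le H\pi_a(x)\quad\text{for }x\sim y,\qquad\text{where }H:=12\Delta/\kappa\ge24.
\end{equation}
Every density also satisfies \eqref{e.har}. By \eqref{e.mtp}, we have $\Eb\pi_p=1$ for $p\in\cE$. The resolvent identity gives, for $a,b\in\cB$,
\begin{equation}\label{e.res}
\pi_b(z)-\pi_a(z)=\sum_{(x,y)\in\vec E}\pi_b(x)\,(b-a)(x,y)\,\bigl(g_a(y,z)-g_a(x,z)\bigr).
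\end{equation}

Throughout, $0<\eta\le1/12$ and
\[
\gamma:=\tfrac12-\tfrac1d-\eta\ge\tfrac1{12}.
\]
This is where $d\ge3$ is used. Call a positive function $\pi$ on $V$ \textbf{$(M,\eta)$-flat} if there is $c>0$ such that $M^{-1}\br z^{-\eta}\le\pi(z)/c\le M\br z^\eta$ for all $z$. Put
\[
X_\eta(\pi):=\sup_z\bigl(|\log\pi(z)|-\eta\log\br z\bigr)\ge0,\qquad
X^\circ_\eta(\pi):=X_\eta\bigl(\pi/\pi(o)\bigr)\le2X_\eta(\pi).
\]
If either of these is at most $\log M$, then $\pi$ is $(M,\eta)$-flat. For invariant random $\pi$ and $r\eta>d$, we have
\begin{equation}\label{e.X}
\E e^{rX_\eta(\pi)}\le\sum_z\br z^{-r\eta}\,\E[\pi(z)^r+\pi(z)^{-r}]\le C\,\Eb[\pi^r+\pi^{-r}],
\end{equation}
with $C$ independent of $\pi$.

The first lemma is deterministic. It uses the level-set method of Stampacchia (1965). For related comparisons of the stationary densities of two diffusions, see Bogachev, Kirillov and Shaposhnikov (2014).

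\begin{lemma}\label{l.level}
Let $a,b\in\cB$ with $h:=b-a\in\ell^2(\vec E)$. Put $u:=\pi_b/\pi_a$ and $\phi:=\pm\log u$, with the sign chosen so that $\phi(o)\ge0$. For $0<t<\phi(o)$, the component $A_t$ of $o$ in $\{\phi>t\}$ is finite. Furthermore:
\begin{enumerate}
\item[(i)] If $h$ is supported on the edges leaving $N$ vertices, then $H^{-4N}\le u\le H^{4N}$ on $V$.
\item[(ii)] If $\pi_a$ is $(M,\eta)$-flat, then for each real $n\ge1$, the set of $t$ with $|A_t|\ge n$ has Lebesgue measure at most $\iota^{-1}H^6Mn^{-\gamma}\|h\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $h$ vanishes at infinity, \eqref{e.res} shows that $u\to1$ at infinity. Thus $A_t$ is finite. Put $s:=e^{\pm t}$ and
\[
J(x,y):=\pi_b(x)b(x,y)-s\pi_a(x)a(x,y)=\pi_a(x)\bigl[(u(x)-s)\,b(x,y)+s\,h(x,y)\bigr].
\]
Summing \eqref{e.bal} over $A_t$, for both $b$ and $a$, we get
\[
\sum_{x\in A_t,\ y\notin A_t,\ y\sim x}\bigl(J(x,y)-J(y,x)\bigr)=\lambda\sum_{x\in A_t}\bigl[(1-s)-\pi_a(x)(u(x)-s)\bigr].
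\]
With the upper sign, the right side is negative, and $u(x)>s\ge u(y)$ in each term on the left. With the lower sign, all these inequalities are reversed. In both cases, summing over the same pairs,
\begin{multline*}
\sum\bigl[\pi_a(x)b(x,y)\,|u(x)-s|+\pi_a(y)b(y,x)\,|s-u(y)|\bigr]\\
\le s\sum\bigl[\pi_a(x)|h(x,y)|+\pi_a(y)|h(y,x)|\bigr].
\end{multline*}
For an edge $e=\{x,y\}$, put
\[
\pi_e:=\max(\pi_a(x),\pi_a(y)),\qquad h_e:=|h(x,y)|+|h(y,x)|,\qquad \nabla_e\phi:=|\phi(x)-\phi(y)|.
\]
By \eqref{e.har}, $\nabla_e\phi\le2\log H$. Hence for $e\in\partial A_t$, we have $|u(x)-u(y)|\ge sH^{-2}\nabla_e\phi$. Using also $b\ge1/H$ and $\pi_a(x),\pi_a(y)\ge\pi_e/H$, we obtain
\begin{equation}\label{e.flux}
\sum_{e\in\partial A_t}\pi_e\nabla_e\phi\le H^4\sum_{e\in\partial A_t}\pi_eh_e.
\end{equation}

The left side is positive. So in case (i), $\partial A_t$ contains an edge incident to one of the $N$ vertices, say $x$, and then $|t-\phi(x)|\le2\log H$. As this holds for all $t\in(0,\phi(o))$, we get $\phi(o)\le4N\log H$. The same argument applies with any vertex in place of $o$.

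For (ii), let $v\ge1$ and $I_v:=\{t: v\le|A_t|<2v\}$. Let $\tau_e$ be the measure of the set of $t\in I_v$ with $e\in\partial A_t$. Then $\tau_e\le\nabla_e\phi$. The sets $A_t$ are nested and connected, and they contain $o$. Hence the set $F$ of edges that meet some $A_t$ with $t\in I_v$ has at most $2\Delta v$ elements, and their endpoints satisfy $\br z\le3v$. Integrating \eqref{e.flux} over $I_v$ gives
\[
\sum_F\pi_e\tau_e^2\le H^4\sum_F\pi_e\tau_eh_e,\qquad\text{whence}\qquad
\sum_F\pi_e\tau_e^2\le H^8\sum_F\pi_eh_e^2.
\]
On $F$, the weights $\pi_e$ differ by a factor of at most $M^2(3v)^{2\eta}$. Thus $\|\tau\|_2\le\sqrt2H^4M(3v)^\eta\|h\|_2$. On the other hand, \eqref{e.iso} gives
\begin{equation}\label{e.shell}
\iota\,v^{1-1/d}\,|I_v|\le\sum_F\tau_e\le\sqrt{2\Delta v}\,\|\tau\|_2.
\end{equation}
Therefore $|I_v|\le\iota^{-1}H^5Mv^{-\gamma}\|h\|_2$. Sum over $v=2^kn$, $k\ge0$, using $\sum_k2^{-k/12}<18<H$.
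\end{proof}

An $\ell^2$ Lipschitz bound does not by itself imply concentration under a general product measure. Here it does, because the effect of a local change is controlled by the derivative. We exploit this through a sup-convolution, a device familiar in concentration of measure from Maurey (1991). For balanced environments, Guo and Tran (2023) combined a sensitivity formula like \eqref{e.res} with an Efron--Stein inequality.

From now on, $N$ is the largest volume of a ball of radius $R$, and $f(a):=\log\pi_a(o)$.

\begin{lemma}\label{l.conc}
Fix $\lambda$, $p\in\cE$, $\beta\ge0$ and $L>0$. Suppose that with probability at least $1/2$,
\begin{equation}\label{e.lip}
|f(b)-f(p)|\le\beta+L\|b-p\|_2\qquad\text{for all }b\in\cB.
\end{equation}
Put $\sigma:=H^{9N}L$ and $Y:=f(p)-\log\E\pi_p(o)$. Then for all real $s$,
\[
\log\E e^{sY}\le|s|\,(2\beta+2\sigma+\sigma^2/2)+s^2\sigma^2/2.
\]
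\end{lemma}

\begin{proof}
By \eqref{e.res}, $f$ has the continuous partial derivatives
\[
\partial_{(x,y)}f(b)=\pi_b(x)\bigl(g_b(y,o)-g_b(x,o)\bigr)/\pi_b(o).
\]
Suppose that $b,b'\in\cB$ differ only on a set $F$ of edges leaving at most $N$ vertices, and by at most $1$ on each edge. Then \eqref{e.res} reads
\[
e^{f(b')-f(b)}-1=\sum_{(x,y)\in F}\frac{\pi_{b'}(x)}{\pi_b(x)}\,(b'-b)(x,y)\,\partial_{(x,y)}f(b).
\]
Apply Lemma \ref{l.level}(i) to both sides, using $|\log\rho|\le|\rho-1|/\min(\rho,1)$ on the left. This gives
\begin{equation}\label{e.tame}
|f(b')-f(b)|\le H^{8N}\sum_{e\in F}|\partial_ef(b)|.
\end{equation}

For $a\in\cA$, define
\[
\Psi_\pm(a):=\max_{b\in\cB}\bigl(\pm f(b)-L\|b-a\|_2\bigr)\ge\pm f(a).
\]
The expression in parentheses is upper semicontinuous in $(a,b)$, and $\cB$ is compact. So the maximum is attained, and $\Psi_\pm$ is bounded and measurable. We claim that each of $\Psi_\pm(p)$ satisfies the hypothesis of Lemma \ref{l.blm}.

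Fix a sign and $\xi$. Let $a:=p_\xi$, let $b$ be a maximizer, and put $h:=b-a\in\ell^2$. Call a directed edge $e$ \emph{slack} if $|h(e)|<\kappa/2$, and \emph{tight} otherwise. If $k$ is small and supported on finitely many slack edges, then $b+k\in\cB$, and maximality gives $\pm(f(b+k)-f(b))\le L\|k\|_2$. Hence
\[
\sum_{e\text{ slack}}(\partial_ef(b))^2\le L^2.
\]
Put $c_e:=H^{8N}|\partial_ef(b)|$ for slack $e$ and $c_e:=2L/\|h\|_2$ for tight $e$. There are at most $4\|h\|_2^2/\kappa^2$ tight edges, so $\sum_ec_e^2\le2H^{16N}L^2$.

Now change the label at $z$. This replaces $a$ by some $a^z\in\cA$ that agrees with $a$ off the set $F_z$ of directed edges whose tail is within distance $R$ of $z$. Define $b^z:=b+a^z-a$ on slack edges and $b^z:=b$ on tight edges. Then $b^z\in\cB$. The vector $b^z-a^z$ agrees with $h$ except on the tight edges of $F_z$, where its entries are at most $2$ in absolute value. If there are $j\ge1$ such edges, then
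\[
\|b^z-a^z\|_2\le(\|h\|_2^2+4j)^{1/2}\le\|h\|_2+2j/\|h\|_2.
\]
Use $b^z$ as a competitor in the definition of $\Psi_\pm(a^z)$. Together with \eqref{e.tame}, this gives $\Psi_\pm(a)-\Psi_\pm(a^z)\le\sum_{e\in F_z}c_e$. Since $|F_z|\le N\Delta$ and each edge lies in at most $N$ of the sets $F_z$,
\[
\sum_z\bigl(\Psi_\pm(a)-\Psi_\pm(a^z)\bigr)_+^2\le N^2\Delta\sum_ec_e^2\le\sigma^2.
\]
This proves the claim.

Write $\mu_\pm:=\E\Psi_\pm(p)$. Lemma \ref{l.blm} yields
\[
\log\E e^{\pm sf(p)}\le s\mu_\pm+s^2\sigma^2/2\qquad(s\ge0).
\]
The variable $\Psi_+(p)+\Psi_-(p)$ has standard deviation at most $2\sigma$, and by \eqref{e.lip} it has a median at most $2\beta$. Hence $\mu_++\mu_-\le2\beta+2\sigma$. Finally,
\[
-\mu_-\le\E f(p)\le\log\E\pi_p(o)\le\mu_++\sigma^2/2.
\]
These three bounds give the result.
\end{proof}

Let us combine the two lemmas. In Lemma \ref{l.level}, the set $A_t$ contains every ball about $o$ of radius less than $(\phi(o)-t)/(2\log H)$. So $|A_t|<n$ implies $\phi(o)-t\le Cn^{1/d}$. Thus, when $\pi_p$ is $(M,\eta)$-flat, \eqref{e.lip} holds with $\beta=Cn^{1/d}$ and $L=\iota^{-1}H^6Mn^{-\gamma}$. Also, each $\log\pi_p(o_i)$ differs from $Y$ by a bounded amount, by \eqref{e.har} and $\Eb\pi_p=1$. We conclude that \emph{if $\pi_p$ is $(M,\eta)$-flat with probability at least $1/2$, then}
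\begin{equation}\label{e.mom}
\log\Eb\,\pi_p^s\le C\bigl(|s|\,n^{1/d}+s^2n^{-2\gamma}\bigr)\qquad(s\in\mathbb R,\ n\ge1),
\end{equation}
\emph{where $C$ depends on $G,\Gamma,\kappa,R,M$, but not on $p$ or $\lambda$.}

The next lemma identifies limits as the killing is removed.

\begin{lemma}\label{l.ratio}
Let $p\in\cE$ have a density $\nu$. Let $p_k\to p$ in $\cE$ and $\lambda_k\to0$, and let $\pi_k$ be $\pi_{p_k}$ with killing rate $\lambda_k$. Then for each $z$, we have $\pi_k(z)/\pi_k(o)\to\nu(z)/\nu(o)$ in probability.
\end{lemma}

\begin{proof}
Put $u:=\pi_k/\nu$. For $y\sim x$, put $\rho(y,x):=u(y)/u(x)\in[H^{-2},H^2]$ and $Q(y,x):=\nu(y)p(y,x)$. Stationarity says that $\sum_{y\sim x}Q(y,x)=\sum_{y\sim x}Q(x,y)$. Using this and then \eqref{e.bal}, we get
\begin{align*}
\sum_{y\sim x}Q(y,x)\bigl(\rho(y,x)-1\bigr)
&=\frac{\nu(x)}{\pi_k(x)}\sum_{y\sim x}\bigl[\pi_k(y)p(y,x)-\pi_k(x)p(x,y)\bigr]\\
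&\le\nu(x)\Bigl[\lambda_k+\sum_{y\sim x}\bigl(H|p-p_k|(y,x)+|p-p_k|(x,y)\bigr)\Bigr].
\end{align*}
The mean of the last expression tends to $0$ by dominated convergence.

For bounded invariant $\psi$, stationarity and \eqref{e.mtp} give $\Eb\sum_{y\sim x}Q(y,x)(\psi(y)-\psi(x))=0$. Apply this to truncations of $\log u$, whose increments are at most $2\log H$. In the limit we get $\Eb\sum_{y\sim x}Q(y,x)\log\rho(y,x)=0$. Therefore
\[
\Eb\sum_{y\sim x}Q(y,x)\bigl(\rho(y,x)-1-\log\rho(y,x)\bigr)\to0.
\]
The weights $Q$ are a.s.\ positive and do not depend on $k$, so $\rho\to1$ in probability on every edge.
\end{proof}

We now obtain a criterion that involves no smallness of the disorder.

\begin{proposition}\label{p.crit}
Let $p\in\cE$. Suppose that there is $M$ such that for every $\lambda$, the function $\pi_p$ is $(M,1/12)$-flat with probability at least $1/2$. Then $p$ is regular.
\end{proposition}

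\begin{proof}
By \eqref{e.mom} with $n=1$, each positive and negative moment of $\pi_p$ is bounded uniformly in $\lambda$. By weak compactness in $L^2$ and Mazur's lemma, there are finite convex combinations $\nu_k$ of the functions $\pi_p$ with $\lambda\le1/k$ that converge in $L^2$ and a.s.\ at every vertex. By \eqref{e.bal}, the limit is a.s.\ stationary. Let $\nu$ be this limit on the invariant event that it exists and is stationary, and let $\nu:=0$ otherwise. Then $\nu$ is a density and an equivariant function of the environment. By Lemma \ref{l.ratio}, the quotient of any two densities is a.s.\ constant on $V$. By ergodicity it equals $1$.

Now fix any $\eta\in(0,1/12]$. By \eqref{e.X}, there is $M'$ such that for every $\lambda$, the function $\pi_p$ is $(M',\eta)$-flat with probability at least $1/2$. So \eqref{e.mom} holds for this $\eta$. By convexity and Fatou's lemma, it also holds with $\nu$ in place of $\pi_p$ when $|s|\ge1$. For large $t$, choose $n^{1/d}=t/(2C)$ and $s=\pm tn^{2\gamma}/(4C)$. Markov's inequality gives
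\[
\Eb\,\mathbf 1_{\{|\log\nu|>t\}}\le2\exp\bigl(-t^2n^{2\gamma}/(16C)\bigr)=2\exp\bigl(-c\,t^{d(1-2\eta)}\bigr)
\]
with $c>0$. Since $\eta$ is arbitrary, the required tail bound follows.

For the Green function, take $\eta=1/12$ and $W:=e^{X_\eta(\nu)}$. By \eqref{e.X}, $W$ has all moments. The function $u:=g_p(o,\cdot)/\nu$ tends to $0$ at infinity. For $0<t<u(o)$, let $A_t$ be the component of $o$ in $\{u>t\}$. The net flux out of $A_t$ is at most $1$ for the measure $g_p(o,\cdot)$, and it is $0$ for $t\nu$. Subtracting, we find
\[
\sum_{x\in A_t,\ y\notin A_t}\bigl[\nu(x)p(x,y)(u(x)-t)+\nu(y)p(y,x)(t-u(y))\bigr]\le1.
\]
In the notation of Lemma \ref{l.level}, this implies $\sum_{e\in\partial A_t}\nu_e\nabla_eu\le H^2$. Define $I_v$ and $\tau$ as there. Integration over $I_v$ gives $\|\tau\|_2^2\le H^2W(3v)^\eta|I_v|$. By \eqref{e.shell},
\[
|I_v|\le CWv^{\eta-1+2/d}\le CWv^{-1/4}.
\]
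Summing over $v=2^k$ gives $g_p(o,o)\le CW\nu(o)\le CW^2$. As $\lambda\downarrow0$, the left side increases to $\sum_kp^k(o,o)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.open}]
Take $\eta:=1/12$ and $r:=12d+1$. Since $\nu$ is stationary, the matrix $\Pi(x,y):=\lambda\nu(y)g_p(y,x)/\nu(x)$ is stochastic. Also $\pi_p/\nu=\Pi(1/\nu)$. For $s=\pm2r$, Jensen's inequality gives
\[
\nu(x)^{1-s}\pi_p(x)^s\le\lambda\sum_y\nu(y)^{1-s}g_p(y,x).
\]
By \eqref{e.mtp}, $\Eb[\nu^{1-s}\pi_p^s]\le\Eb\nu^{1-s}$. By the Cauchy--Schwarz inequality,
\[
\bigl(\Eb\pi_p^{s/2}\bigr)^2\le\Eb\nu^{1-s}\ \Eb\nu^{s-1}.
\]
The right side is finite because $2r+1\le25d$, and it does not depend on $\lambda$.

Put $\Phi(p',\lambda):=\E X^\circ_\eta(\pi_{p'})$. By \eqref{e.X}, we may choose a finite $T$ with
\[
T>\max\Bigl\{\sup_\lambda\Phi(p,\lambda),\ \E X^\circ_\eta(\nu),\ \log4\Bigr\}.
\]
When $\lambda$ is bounded away from $0$, the functions $\log\pi_a$ are uniformly bounded, so the supremum in $X^\circ_\eta$ may be taken over a fixed finite set. Hence $\Phi$ is continuous on $\cE\times(0,4\Delta]$. Also, $\Phi(p',4\Delta)\le\log4$ for all $p'$. If $\Phi(p',\lambda)\le T$, then $\pi_{p'}$ is $(e^{2T},\eta)$-flat with probability at least $1/2$. By Proposition \ref{p.crit}, it therefore suffices to show that for $p'$ close to $p$, we have $\Phi(p',\lambda)<T$ for all $\lambda$.

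If not, the intermediate value theorem gives $p_k\to p$ and $\lambda_k$ with $\Phi(p_k,\lambda_k)=T$. Continuity and the choice of $T$ force $\lambda_k\to0$. Let $\pi_k$ be as in Lemma \ref{l.ratio}. By \eqref{e.mom}, each positive and negative moment of $\pi_k$ is bounded uniformly in $k$. So restricting the supremum in $X^\circ_\eta(\pi_k)$ to $\br z\le\ell$ lowers its mean by at most
\[
\sum_{\br z>\ell}\br z^{-r\eta}\,\E\Bigl[\Bigl(\frac{\pi_k(z)}{\pi_k(o)}\Bigr)^r+\Bigl(\frac{\pi_k(o)}{\pi_k(z)}\Bigr)^r\Bigr]\le C\sum_{\br z>\ell}\br z^{-r\eta}.
\]
This tends to $0$ as $\ell\to\infty$, uniformly in $k$. For $\br z\le\ell$, the variables $\log(\pi_k(z)/\pi_k(o))$ are bounded by \eqref{e.har} and converge in probability by Lemma \ref{l.ratio}. Letting $k\to\infty$ and then $\ell\to\infty$, we get $T\le\E X^\circ_\eta(\nu)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.weak}]
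If $p$ is deterministic, then $\pi_p$ is constant on orbits and $\Eb\pi_p=1$. A subsequential limit as $\lambda\to0$ is a density that takes finitely many values, all positive. The deterministic members of $\cE$ form a compact set, so Theorem \ref{t.open} gives one $\eps$ for all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Every i.i.d.\ $\kappa$-elliptic law can be realized in $\cE(\kappa,0)$. If one realization is regular, then its density, being a function of the environment, transfers to every system carrying an environment with that law. The assertions about $\Ph_0$ then follow from the theorem of Lyons and Schramm and the positivity of $\nu$. Thus (a) follows from Corollary \ref{c.weak}.

For (b), we use a theorem of Guo and Tran (2022), restated as Theorem B in Guo and Tran (2023). It says that the density of a balanced i.i.d.\ $\kappa$-elliptic environment satisfies $c\,U^{-s}\le\nu(0)\le C\,U^{d-1}$, where $c,C,s$ are positive constants and $U>0$ is a random variable with $\E\exp(c\,U^{d-1/2})<\infty$. In particular, it has all positive and negative moments.

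If no $\eps(d,\kappa)$ worked in (b), there would be a sequence of single-site laws violating the conclusion along which the quantity in (b) tends to $0$. A subsequence converges weakly to a balanced $\kappa$-elliptic law. By Skorokhod's representation theorem, we can realize this as convergence in $\cE(\kappa,0)$. That contradicts Theorem \ref{t.open}.

For (c), we take $d$ large, $\delta:=10^{-6}$, $K:=d^\delta$, $\kappa:=1/(2dK)$ and $\kappa':=K/(2d)$. Then $N=\iota=1$ and $H\le d^3$. Put
\[
D:=2K^2,\quad j:=4000,\quad n:=d^{600},\quad\eta:=10^{-4},\quad\beta:=\log(2D^{2j}),\quad M:=e^{2\beta+3}.
\]
Note that $M=O(d^{0.032})$ and $n^{2\eta}=d^{0.12}$. So $M\le d$ and $D^2K^2M^2n^{2\eta}\le d^{1/4}$.

Let $a\in\cA$ be such that $\pi_a$ is $(M,\eta)$-flat, and use the notation of Lemma \ref{l.level}. We claim that
\begin{equation}\label{e.small}
|A_t|<n\quad\Longrightarrow\quad\phi(o)-t\le\beta.
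\end{equation}
By \eqref{e.bal}, the following are the transition probabilities of a chain $(Z_k)$ on $V$ with an added cemetery $\dagger$:
\[
q(x,y):=\frac{\pi_a(y)\,a(y,x)}{(\lambda+a(x))\,\pi_a(x)}\quad(y\sim x),\qquad
q(x,\dagger):=\frac{\lambda}{(\lambda+a(x))\,\pi_a(x)}.
\]
Set $u(\dagger):=1$. Since $D^{-1}\le b/a\le D$, equation \eqref{e.bal} for $b$ gives $D^{-2}qu\le u\le D^2qu$ on $V$. Let $\zeta$ be the minimum of $j$ and the exit time from $A_t$. Writing $E_x$ for expectation for this chain, we obtain
\[
D^{-2j}E_xu(Z_\zeta)\le u(x)\le D^{2j}E_xu(Z_\zeta)\qquad(x\in A_t).
\]

Suppose that $|A_t|<n$. For neighbors $x,y\in A_t$, flatness gives $q(x,y)\le K^2M^2n^{2\eta}/(2d)$. As $j$ is even, the $j$-step transition probabilities of simple random walk are largest on the diagonal. There they are at most $(j/d)^{j/2}$, because the steps of a closed path can be matched in opposite pairs. Let $\theta$ be the maximum over $x\in A_t$ of the probability that $(Z_k)$ stays in $A_t$ for $j$ steps. Then
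\[
D^{2j}\theta\le d^{j/4}\,n\,(j/d)^{j/2}=j^{2000}d^{-400}\le1/2.
\]
If $\phi=\log u$, then $u\le e^t$ at the exit point. So $\max_{A_t}u\le\frac12\max_{A_t}u+D^{2j}e^t$. If $\phi=-\log u$, then $u\ge e^{-t}$ at the exit point. So $u(o)\ge\frac12D^{-2j}e^{-t}$. In both cases \eqref{e.small} follows.

By \eqref{e.small} and Lemma \ref{l.level}(ii), whenever $\pi_p$ is $(M,\eta)$-flat, \eqref{e.lip} holds with this $\beta$ and with $L=H^6Mn^{-1/12}$. The corresponding $\sigma$ is at most $d^{45+1-50}=d^{-4}$. Write $X:=X_\eta(\pi_p)$, and suppose that $\P[X\le2\beta+3]\ge1/2$. Since $\E\pi_p(0)=1$, Lemma \ref{l.conc} and translation invariance give
\[
\P\bigl[|\log\pi_p(z)|>2\beta+1+t\bigr]\le2e^{-d^8t^2/2}\qquad(z\in\Z^d,\ t\ge0).
\]
Take $t=1+\eta\log\br z$ and sum over $z$. At most $k^{2d}$ points have $\br z=k$, so
\[
\P[X>2\beta+2]\le2e^{-d^8/2}\sum_z\br z^{-\eta d^8}\le1/4.
\]

Let $\Lambda$ be the set of $\lambda\in(0,4\Delta]$ for which $\P[X\le2\beta+2]\ge3/4$. It contains $4\Delta$. Since $X$ is continuous in $\lambda$ for each $\xi$, the set $\Lambda$ is relatively closed, and $\P[X\le2\beta+3]\ge1/2$ in a neighborhood of $\Lambda$. By the preceding paragraph, $\Lambda$ is also relatively open. Hence $\Lambda=(0,4\Delta]$, and Proposition \ref{p.crit} applies.
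\end{proof}

\begin{example}\label{x.perc}
Perform Bernoulli bond percolation on $\Z^d$, $d\ge3$. Give the open edges conductance $1$ and the closed edges any fixed conductance $c>0$. The network walk has a density proportional to the sum of the conductances at a vertex, which is bounded above and below. Now mark each vertex independently with a small probability. At the marked vertices, replace the transition probabilities using any fixed invariant local rule that is uniformly elliptic. This generally destroys reversibility. By Theorem \ref{t.open}, if the marks are sparse enough, there is still an equivalent stationary measure for the environment and the percolation scenery.
\end{example}

\begin{example}\label{x.trap}
Use the fair-coin rule of Example \ref{x.line} on $\Z^d$, $d\ge3$, with $\eps$ small enough for (a). Consider the event that, at each $x$ with $|x|_1\le r$, the edges of weight $1+\eps$ leaving $x$ are exactly those that lead closer to $0$. It has probability at least $e^{-Cr^d}$. On this event, the transition probabilities from these sites are those of the network with conductances $c(x,y):=(1+\eps)^{-\min(|x|_1,|y|_1)}$. Put $\mu(x):=\sum_yc(x,y)$. Then $\nu/\mu$ is harmonic for this network on $\{|x|_1<r\}$. By the minimum principle, $\nu(0)\ge(1+\eps)^{r-1}\nu(z)$ for some $z$ with $|z|_1=r$. Translation invariance and a union bound now give
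\[
\P\bigl[|\log\nu(0)|\ge\tfrac12(r-1)\log(1+\eps)\bigr]\ge e^{-C'r^d}.
\]
Thus the expectation in \eqref{e.tail} is infinite for every $\alpha>d$.
\end{example}

\section*{References}
\begingroup\small\parindent=0pt\parskip=3pt

Baur, E. and Bolthausen, E. (2015) Exit laws from large balls of (an)isotropic random walks in random environment, \emph{Ann. Probab.} \textbf{43}, 2859--2948.

Benjamini, I., Lyons, R., Peres, Y. and Schramm, O. (1999) Group-invariant percolation on graphs, \emph{Geom. Funct. Anal.} \textbf{9}, 29--66.

Berger, N., Cohen, M. and Rosenthal, R. (2016) Local limit theorem and equivalence of dynamic and static points of view for certain ballistic random walks in i.i.d.\ environments, \emph{Ann. Probab.} \textbf{44}, 2889--2979.

Bogachev, V. I., Kirillov, A. I. and Shaposhnikov, S. V. (2014) The Kantorovich and variation distances between invariant measures of diffusions and nonlinear stationary Fokker--Planck--Kolmogorov equations, \emph{Math. Notes} \textbf{96}, 855--863.

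Bolthausen, E. and Sznitman, A.-S. (2002) On the static and dynamic points of view for certain random walks in random environment, \emph{Methods Appl. Anal.} \textbf{9}, 345--376.

Boucheron, S., Lugosi, G. and Massart, P. (2013) \emph{Concentration Inequalities}. Oxford University Press.

Bricmont, J. and Kupiainen, A. (1991) Random walks in asymmetric random environments, \emph{Comm. Math. Phys.} \textbf{142}, 345--420.

Drewitz, A. and Ram\'\i rez, A. F. (2014) Selected topics in random walk in random environment, in \emph{Topics in Percolative and Disordered Systems}, Springer; arXiv:1309.2589.

Fehrman, B. (2017) On the existence of an invariant measure for isotropic diffusions in random environment, \emph{Probab. Theory Related Fields} \textbf{168}, 409--453.

Guo, X. and Tran, H. V. (2022) Stochastic integrability of heat-kernel bounds for random walks in a balanced random environment, arXiv:2209.14293.

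Guo, X. and Tran, H. V. (2023) Optimal convergence rates in stochastic homogenization in a balanced random environment, arXiv:2301.01267.

Kalikow, S. A. (1981) Generalized random walk in a random environment, \emph{Ann. Probab.} \textbf{9}, 753--768.

Kozlov, S. M. (1985) The method of averaging and walks in inhomogeneous environments, \emph{Russian Math. Surveys} \textbf{40}, 73--145.

Lawler, G. F. (1982) Weak convergence of a random walk in a random environment, \emph{Comm. Math. Phys.} \textbf{87}, 81--87.

Lyons, R. and Schramm, O. (1999) Stationary measures for random walks in a random environment with random scenery, \emph{New York J. Math.} \textbf{5}, 107--113; arXiv:math/9905151.

OpenAI (2026) Directional transience implies ballisticity, preprint, \texttt{github.com/openai/math}.

Peretz, T. (2022) Environment viewed from the particle and slowdown for ballistic RWRE in low dimensions, arXiv:2204.12238.

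Sabot, C. (2013) Random Dirichlet environment viewed from the particle in dimension $d\ge3$, \emph{Ann. Probab.} \textbf{41}, 722--743.

Solomon, F. (1975) Random walks in a random environment, \emph{Ann. Probab.} \textbf{3}, 1--31.

Stampacchia, G. (1965) Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus, \emph{Ann. Inst. Fourier} \textbf{15}, 189--257.

Sznitman, A.-S. and Zeitouni, O. (2006) An invariance principle for isotropic diffusions in random environment, \emph{Invent. Math.} \textbf{164}, 455--567.

Woess, W. (2000) \emph{Random Walks on Infinite Graphs and Groups}. Cambridge University Press.

\endgroup
\end{document}
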